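\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,booktabs,enumitem,lmodern}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\ATT}{\mathrm{Attention}}
\newcommand{\BMIP}{\mathrm{BatchMaxIP}}
\newcommand{\COV}{\#\mathrm{OV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vct}[1]{\bm{#1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\ind}[1]{\mathbf 1[#1]}

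\title{Softmax Attention Beyond Range Searching:\\
Inverse-Polylogarithmic Savings in the Dimension\\
and an Equivalence with Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evaluating softmax attention directly on $n$ tokens takes quadratic time. For unrestricted temperature in dimension $d$, the known subquadratic algorithms come from geometric range searching and take time $n^{2-\Theta(1/d)}$. Huang and Chen recently brought this exponent down to the classical one for maximum inner product, and asked whether the two problems have the same complexity.

We improve the dependence on the dimension exponentially. If all magnitudes and the inverse error are at most $n^C$, we compute attention deterministically in time
$$n^{2-1/\polylog(Cd)}.$$
This holds for every fixed $d$, and for growing $d$ up to $2^{(\log n)^{1/100}}$. The same bound holds for offline halfspace counting and batch maximum inner product on integer inputs. We also prove that attention in constant dimension is equivalent to counting, for each of $n$ Boolean vectors of logarithmic length, the vectors orthogonal to it in a second list: the two problems have the same limiting exponent. By this equivalence, time $n^{2-\omega(1/\log d)}$ for attention would improve the best known algorithm for Orthogonal Vectors.
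\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

An attention layer lets every token of a sequence read from every other token~\cite{vaswani}. This accounts for much of the power of Transformers, and also for a running time that is quadratic in the length of the sequence. How much of that time is necessary is a basic question in fine-grained complexity.

Formally, the input consists of queries $\vct q_1,\ldots,\vct q_n\in\Q^d$, keys $\vct k_1,\ldots,\vct k_n\in\Q^d$, and values $v_1,\ldots,v_n\in\Q$. The task is to approximate
\begin{equation}
\label{eq:att}
o_i=\frac{\sum_{j=1}^n\e^{\vct q_i\cdot\vct k_j}v_j}{\sum_{j=1}^n\e^{\vct q_i\cdot\vct k_j}}\qquad(i=1,\ldots,n)
\end{equation}
to additive error $\eps$. The inverse temperature is part of the queries. We allow the magnitudes and $1/\eps$ to be polynomial in $n$, which includes temperatures low enough to turn the softmax into an exact maximum.

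In this regime, Gupta, Huang, Saha, Xu, and Ye~\cite{ghsxy} obtained time $\widetilde O(n^{2-1/d})$ for fixed $d$. Huang and Chen~\cite{hc} improved it to $\widetilde O(n^{2-2/(\lfloor d/2\rfloor+1)})$. Their bound equals the one known since the 1990s for batch maximum inner product~\cite{chan96}, a problem that reduces to attention. In the other direction, the Orthogonal Vectors Hypothesis forces the exponent to approach $2$ as $d$ grows~\cite{sxy}.

Two questions remain. The first is how fast the exponent must approach $2$. A saving of order $1/d$ is characteristic of space partitions, and it is worth only a constant factor once $d$ reaches $\log n$. The second is which problem captures the complexity of attention. Huang and Chen conjecture that it is maximum inner product.

In this work, we show that the saving is at least $1/\polylog d$, and that attention is equivalent to an exact counting problem.

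\subsection{Results}

\begin{theorem}[Attention; proof in Section~\ref{subsec:mainproof}]
\label{thm:main}
There is an absolute constant $c_0>0$ with the following property. Fix an integer $C\ge1$, and let $d\le2^{O((\log n)^{1/100})}$. Attention in dimension $d$, with magnitudes and $1/\eps$ at most $n^C$, can be computed deterministically in time
$$O\bigl(n^{2-c_0/\log^{36}(4Cd)}\bigr).$$
\end{theorem}

For $d=\polylog n$ the time is $n^{2-1/\poly(\log\log n)}$, which is below $n^2/2^{(\log n)^{0.99}}$ for large $n$. We know of no earlier superpolylogarithmic saving for attention at unrestricted temperature in dimension $d\ge\log n$. Table~\ref{tab:results} compares the bounds.

\begin{table}[ht]
\centering
\caption{The saving $\sigma$ in a running time $n^{2-\sigma}$, for fixed $C$. An asymptotically larger saving than the one in the last column would improve the best known algorithm for Orthogonal Vectors. This follows from Corollary~\ref{cor:barrier} in the first row, and from a direct embedding in the second.}
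\label{tab:results}
\smallskip
\begin{tabular}{@{}lcccc@{}}
\toprule
Dimension&\cite{ghsxy}&\cite{hc}&\textbf{This work}&Barrier\\
\midrule
fixed $d$&$1/d$&$2/(\lfloor d/2\rfloor+1)$&$1/\polylog d$&$1/\log d$\\
$d=\log^2n$&--&--&$1/\poly(\log\log n)$&$1/\log\log n$\\
\bottomrule
\end{tabular}
\end{table}

The algorithm rests on a new bound for offline halfspace counting, whose classical exponent is $2-2/(d+1)$~\cite{matousek}.

\begin{theorem}[Halfspace counting; proof in Section~\ref{subsec:hcproof}]
\label{thm:hc}
There is an absolute constant $c_1>0$ with the following property. Fix an integer $C\ge1$, and let $d\le2^{O((\log n)^{1/100})}$. Halfspace counting (Definition~\ref{def:hc}) in dimension $d$, on integers of at most $C\log n$ bits, can be solved deterministically in time $O(n^{2-c_1/\log^{36}(4Cd)})$.
\end{theorem}

A bound of the same form follows for Hopcroft's problem, by subtraction, and for batch maximum inner product, by binary search. The usual lifting extends it to exact Euclidean nearest- and furthest-neighbor distances.

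For the second question, let $\COV_c$ be the following problem. Given two lists of $n$ vectors in $\{0,1\}^{\lfloor c\log n\rfloor}$, report for every vector of the first list how many vectors of the second are orthogonal to it.

\begin{theorem}[Equivalence with counting; proof in Sections~\ref{subsec:ov-to-att} and~\ref{subsec:att-to-ov}]
\label{thm:equiv}
Fix $0<\eta\le1/10$.
\begin{enumerate}[label=(\alph*)]
\item For every fixed $c\ge1$, the problem $\COV_c$ reduces to $O(n^{4\eta})$ attention instances with $n+1$ tokens, $C=4$, and dimension $O(c^2\eta^{-4}\log^2(c/\eta))$.
\item For all fixed $d$ and $C$ there is a constant $c$ such that attention reduces to $O(n^{13\eta})$ instances of $\COV_c$.
\end{enumerate}
Both reductions are deterministic, and their additional times are $O(n^{1+4\eta})$ and $O(n^{1+13\eta})$.
\end{theorem}

\paragraph{Consequences for the optimal exponents.}
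As in~\cite{hc}, let $\alpha_{\ATT}(d)$ be the infimum of the exponents that Las Vegas algorithms achieve in dimension $d$ for every fixed $C$. Let $\alpha_{\COV}(c)$ be the corresponding infimum for $\COV_c$. Both functions are nondecreasing and lie in $[1,2]$. Letting $\eta\to0$ in Theorem~\ref{thm:equiv} gives
\begin{equation}
\label{eq:limit}
\lim_{d\to\infty}\alpha_{\ATT}(d)=\lim_{c\to\infty}\alpha_{\COV}(c).
\end{equation}
The conjecture of~\cite{hc} states that $\alpha_{\ATT}(d)=\alpha_{\BMIP}(d)$, where the right side is the analogous exponent for batch maximum inner product. By~\eqref{eq:limit}, it would turn any $n^{2-\delta}$ bound for maximum inner product in all fixed dimensions into a truly subquadratic algorithm for exact counting. No such implication is known.

\paragraph{Scope.}
We neither prove nor refute that conjecture. Our exponent depends on $C$, although only through $\log C$, whereas the geometric exponents do not. Thus Theorem~\ref{thm:main} improves on~\cite{hc} for each fixed $C$ and all sufficiently large $d$, but it does not bound $\alpha_{\ATT}(d)$. The constants are large and the improvement is purely asymptotic. We have not tried to reduce the power $36$.

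\subsection{Technical Overview}

Attention reduces to halfspace counting through short score windows and polynomial moments. To count, we divide the keys into groups of size $n^{1/\polylog d}$. For every query and group we find the number of keys of the group in the query's halfspace, in amortized time much smaller than the size of the group.

\subsubsection{From Halfspaces to Small Primes}
We first write the indicator of a halfspace as a short sum of terms $\exp(2\pi\mathrm i\,\vct\xi\cdot\vct\theta)$. Here $\vct\xi$ is a string of $\poly(d)\log n$ bits that depends on the query, and $\vct\theta$ depends on the key. We round $\vct\theta$ to multiples of $1/q$, where $q=\poly(d)$ is a product of $O(\log d)$ small primes. The rounding error contributes a factor that is close to a low-degree polynomial in $\vct\xi$, and hence to a low-rank matrix. The rounded part is decided by one congruence for each prime $p$, and the indicator of that congruence has low rank modulo a power of $p$. Both directions of Theorem~\ref{thm:equiv} use the same rounding.

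\subsubsection{Combining Different Moduli}
We must now sum an entrywise product of matrices that have low rank over different rings. Suppose that we expand each factor into a linear combination of $0/1$ matrices. Every resulting group sum is then a small nonnegative integer, so it is determined by its residue modulo any one of the prime powers. The moduli can therefore be removed one after another.

The number of terms must be smaller than the group size, and expanding into rank-one terms gives far too many. We use a rank-halving identity instead. It writes a low-rank matrix as a much shorter sum of products of two functions, each of which ignores some bits of the row and column indices.

\subsubsection{Products of Functions That Ignore Bits}
What remains is a sum of products of $r=O(\log d)$ functions, each ignoring its own block of bits. We divide the functions into two halves and sum each half over a group of bit exchanges. The product of the two sums is handled by rectangular matrix multiplication. It contains the desired term together with cross terms. In every cross term the functions pair up so that partners ignore common bits, and each pair becomes one function. Halving $r$ costs only a constant factor in the required block length, so the total loss is $\poly(r)=\polylog d$.

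\subsection{Related Work}

\paragraph{Complexity of attention.}
Alman and Song~\cite{as} gave an almost-linear algorithm for small entries in logarithmic dimension, and conditional hardness for larger entries. Our reduction to halfspace counting follows~\cite{ghsxy}, with narrower windows so that $d$ may grow. Hardness of integer inner-product problems in low dimension was developed by Williams~\cite{wil18}, Chen~\cite{chen}, and Saha, Xu, and Ye~\cite{sxy}. Those works start from the decision version of Orthogonal Vectors, whereas Theorem~\ref{thm:equiv}(a) uses cancellation and starts from counting. Squaring an inner product to test equality is taken from~\cite{wil18}. The block encoding in Section~\ref{subsec:att-to-ov} is that of Chen and Williams~\cite{cw19}. Correcting rounded phases by a low-degree expansion is familiar from nonuniform and approximate Fourier transforms~\cite{ad,cop94}.

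\paragraph{The polynomial method.}
The best known bound for Orthogonal Vectors in dimension $c\log n$, for large $c$, is $n^{2-1/O(\log c)}$~\cite{awy}. Chan and Williams~\cite{cw16} achieved it for counting by modulus amplification~\cite{bt}, of which Lemma~\ref{lem:residue} is a standard form. For Boolean maximum inner product, Alman, Chan, and Williams~\cite{acw} obtained the saving $1/\widetilde O(\sqrt c)$. Bj\"orklund and Kaski~\cite{bk} count pairs by inner product from aggregates taken one prime at a time. We count joint residues.

\paragraph{Thin products and hypercliques.}
Alman and Vassilevska Williams~\cite{av} showed how to compute selected entries of a thin matrix product from shared and private products. Karingula and Lovett~\cite{kl} recast the argument as repeated halving of the inner dimension. Lemma~\ref{lem:short} follows that plan, with an identity whose shared part is polynomially small in the size of the gadget. Pro\-po\-si\-tion~\ref{prop:products} is a rectangular counterpart of the recent hyperclique algorithms~\cite{fischer,alppw,cimy}; see also~\cite{rect}. We do not claim its qualitative content as new, and we prove it because we need polynomial dependence on the number of factors. Both identities use trilinear aggregation in the spirit of~\cite{hk,bd,pan}. The idea of confining cross terms to a sparse set of pairs comes from graphs composed of large induced matchings~\cite{ams}.

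\section{Preliminaries}

Logarithms are binary, $[n]=\{1,\ldots,n\}$, and $\chi(t)=\exp(2\pi\mathrm it)$. For $\vct\xi\in\{0,1\}^D$ and $S\subseteq[D]$, put $\xi_S=\prod_{t\in S}\xi_t$. A function on a Boolean cube \emph{ignores} a set of coordinates if changing them never changes its value.

An attention instance with parameter $C$ asks for the numbers~\eqref{eq:att} to additive error $\eps\ge n^{-C}$. Its inputs are rationals of magnitude at most $n^C$ and encoding length $\polylog n$. Several value channels can be treated one at a time.

\begin{definition}
\label{def:hc}
An instance of \emph{halfspace counting} on $\lambda$-bit integers consists of vectors $\vct x_1,\ldots,\vct x_n,\vct y_1,\ldots,\vct y_n\in\Z^d$ with entries of magnitude less than $2^\lambda$, and marks $\mu_1,\ldots,\mu_n\in\{0,1\}$. The output is $\sum_j\mu_j\ind{\vct x_i\cdot\vct y_j\ge0}$ for every $i$.
\end{definition}

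An integer-valued function of magnitude less than $2^b$ is a linear combination of $2b$ functions with values in $\{0,1\}$, with the fixed coefficients $\pm2^0,\ldots,\pm2^{b-1}$. We call this \emph{bit splitting}. In particular, it reduces integer weights to marks.

\subsection{Computation and Matrix Products}

We count bit operations on a random-access machine. Throughout, $n$ exceeds a threshold that depends on the fixed parameters. Our only nonelementary ingredient is the following form of Coppersmith's theorem~\cite{cop82}; see~\cite{wil14} for an algorithmic account.

\begin{theorem}[Coppersmith]
\label{thm:cop}
If $R\le H^{1/10}$, an $H\times R$ matrix and an $R\times H$ matrix with $b$-bit integer entries can be multiplied deterministically in time $H^2\poly(b,\log H)$.
\end{theorem}

\subsection{Analytic and Modular Estimates}

The number of sets $S\subseteq[D]$ with $|S|\le g$ is at most
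\begin{equation}
\label{eq:monomials}
\binom{D+g}{g}\le(3+3D/g)^g.
\end{equation}

\begin{lemma}[Small phases]
\label{lem:phase}
Let $\vct\epsilon\in\R^D$ satisfy $\|\vct\epsilon\|_\infty\le1/q$, and put $\delta_S=\prod_{t\in S}(\chi(\epsilon_t)-1)$.
\begin{enumerate}[label=(\alph*)]
\item If $g\ge1$ is an integer and $q\ge36D/g$, then for every $\vct\xi\in\{0,1\}^D$,
$$\Bigl|\chi(\vct\xi\cdot\vct\epsilon)-\sum_{|S|<g}\xi_S\delta_S\Bigr|\le2\Bigl(\frac{18D}{qg}\Bigr)^g.$$
\item Let $c\ge1$ and $0<\eta\le1/10$ be fixed, and let $D\le c\log n$. There is an integer $q\ge36$, depending only on $c$ and $\eta$, with $\log q=O(\eta^{-1}\log(c/\eta))$, for which a suitable $g$ gives $O(n^\eta)$ terms and error at most $n^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\chi(\vct\xi\cdot\vct\epsilon)=\sum_S\xi_S\delta_S$ and $|\chi(\epsilon_t)-1|\le2\pi/q$. The sets of size $j\ge g$ contribute at most $(2\pi\e D/(qj))^j\le(18D/(qg))^j$. Summing this geometric series proves~(a).

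For~(b), take $\gamma=\eta/(4\log(c/\eta))$, $g=\lceil\gamma\log n\rceil$, and $q=\lceil36c/\gamma\rceil2^{\lceil3/\gamma\rceil}$. The error is at most $2^{-3g/\gamma}\le n^{-3}$. Since $c/\eta\ge10$, we have $3+3c/\gamma\le(c/\eta)^4$, so~\eqref{eq:monomials} gives $O(n^\eta)$ terms.
\end{proof}

\begin{lemma}[Residues]
\label{lem:residue}
Let $p$ be a prime, let $h\ge1$ and $t$ be integers, and let $\vct a\in\Z_{\ge0}^D$. There are integers $c_S$, each computable in time polynomial in $p$, $h$, and the length of $(\vct a,t)$, such that
$$\ind{\vct\xi\cdot\vct a\equiv t\bmod p}\equiv\sum_{|S|<ph}\xi_Sc_S\pmod{p^h}\qquad(\vct\xi\in\{0,1\}^D).$$
\end{lemma}

\begin{proof}
In $\Z[X]/(X^p-1)$ we have $X^{\vct\xi\cdot\vct a}=\sum_S\xi_S\prod_{j\in S}(X^{a_j}-1)$. Every factor is a multiple of $X-1$, and $(X-1)^p$ is a multiple of $p$ in this ring. Hence the terms with $|S|\ge ph$ are multiples of $p^h$. Take the coefficient of $X^{t\bmod p}$.
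\end{proof}

\section{Reductions between Attention and Counting}
\label{sec:reductions}

\subsection{From Attention to Halfspace Counting}

\begin{lemma}
\label{lem:windows}
Let $C$ be fixed, let $d\le n$, and let $h\le\log n$ be a positive integer. Attention reduces deterministically to
$$K=2^h(d+1)^{O(C\log n/h)}\polylog n$$
instances of halfspace counting in dimension $d+1$ on $O(C\log n)$-bit integers. The additional time is $Kn\poly(d,\log n)$.
\end{lemma}

\begin{proof}
Changing all scores by at most $\delta$ changes a softmax vector by at most $2\delta$ in $\ell_1$. We may therefore round all inputs to a dyadic grid with $O(C\log n)$ bits, at the cost of error $\eps/2$. The scores $s_{ij}=\vct q_i\cdot\vct k_j$ then lie on such a grid as well. For thresholds $\theta_i$ of this kind, the conditions $s_{ij}\ge\theta_i$ become integer halfspaces in dimension $d+1$ after scaling. A simultaneous binary search finds all $M_i=\max_js_{ij}$ with $O(C\log n)$ calls.

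After subtracting $M_i$ from the scores, the denominator in~\eqref{eq:att} is at least one. It therefore suffices to replace each $\e^{s_{ij}-M_i}$ by a number within a suitable $\zeta=n^{-O(C)}$ of it, and to evaluate the resulting numerator and denominator exactly.

Let $L=\lceil\ln(1/\zeta)\rceil$, and use zero when $M_i-s_{ij}\ge L$. Divide the other pairs into the windows
$$t2^{-h}\le M_i-s_{ij}<(t+1)2^{-h}\qquad(0\le t<2^hL).$$
In window $t$, write the weight as $\e^{-t2^{-h}}\e^z$ with $z=s_{ij}-M_i+t2^{-h}\in(-2^{-h},0]$. Round the first factor to $O(C\log n)$ bits. Replace $\e^z$ by its first $g=\lceil\log(2/\zeta)/h\rceil$ Taylor terms, which has error at most $2^{-hg}\le\zeta/2$.

The result is a polynomial in $\vct k_j$ with at most $(d+1)^g$ monomials, whose coefficients depend on $i$ and $t$. It remains to sum each monomial over each window, once with the factor $v_j$ and once without. A window is a difference of two halfspaces. The weights are dyadic numbers with $\polylog n$ bits, so bit splitting completes the reduction.
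\end{proof}

\subsection{Halfspaces as Short Fourier Sums}

\begin{lemma}
\label{lem:fourier}
Let $k\ge2$ and $\ell$ be integers with $k^2\ell\ge2\lambda$ and $2^\ell\ge8dk^2$, and put $u=k\ell$. There are a set $\Omega$ with $|\Omega|\le2^{9u}$, an integer $D\le16d^2k^3u$, and maps $\vct x\mapsto\vct\xi(\vct x)\in\{0,1\}^D$ and $\vct y\mapsto\vct\theta_\rho(\vct y)\in[0,1)^D$ for $\rho\in\Omega$, such that
$$\ind{\vct x\cdot\vct y\ge0}=2^{-5u}\sum_{\rho\in\Omega}\chi\bigl(\vct\xi(\vct x)\cdot\vct\theta_\rho(\vct y)\bigr)$$
for all $\vct x,\vct y\in\Z^d$ with entries of magnitude less than $2^\lambda$. The maps are computable in time $\poly(d,u)$.
\end{lemma}

\begin{proof}
\emph{Digits.} Give each digit of an integer the sign of that integer. Split the entries of $\vct x$ into digits of $\ell$ bits, which form a vector $\vct X$ of length $d'\le dk^2$. Then $\vct x\cdot\vct y=\vct X\cdot\vct Y$, where $\vct Y$ depends only on $\vct y$ and has entries of magnitude less than $2^{2\lambda}\le2^{ku}$. Split $\vct Y=\sum_{j<k}2^{uj}\vct Y_j$ into digits of $u$ bits, and put $Z_j=\vct X\cdot\vct Y_j$. With $E=4^\ell\ge\|\vct X\|_1$, we have $|Z_j|\le E(2^u-1)$. Define $H_k=0$ and $H_j=2^uH_{j+1}+Z_j$. Then
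$$|\vct x\cdot\vct y-2^{uj}H_j|\le E(2^{uj}-1),$$
so $H_j$ has the sign of $\vct x\cdot\vct y$ if $|H_j|\ge E$ or $j=0$.

\emph{Records.} A record is an integer sequence $(h_k=0,h_{k-1},\ldots,h_j)$ with $0\le j<k$, such that all entries before the last have magnitude less than $E$, the last has magnitude less than $2E2^u$, and either $|h_j|\ge E$ or $j=0$. Exactly one record is an initial segment of $(H_k,\ldots,H_0)$, and its last entry is nonnegative if and only if $\vct x\cdot\vct y\ge0$. The number of records is at most $k(2E)^{k-1}4E2^u=2k2^k2^{3u}\le2^{4u}$. A record $\tau$ is this initial segment precisely when
$$W_\tau=\sum_{t=j}^{k-1}(2^uh_{t+1}+Z_t-h_t)^2$$
vanishes. Since $0\le W_\tau<k(4E2^u)^2\le2^{5u}$, we have
$$\ind{W_\tau=0}=2^{-5u}\sum_{0\le b<2^{5u}}\chi(bW_\tau/2^{5u}).$$

\emph{Linearization.} The number $W_\tau$ is a polynomial of degree at most two in $\vct X$, with integer coefficients that depend on $\tau$ and $\vct y$. Write each of its at most $(d'+1)^2$ monomials, including the constant one, as a difference of two nonnegative $2\ell$-bit integers. Let $\vct\xi(\vct x)$ list all these bits, so that $D\le4\ell(d'+1)^2\le16d^2k^3u$. Then $W_\tau=\vct\xi(\vct x)\cdot\vct w_\tau(\vct y)$ for an integer vector $\vct w_\tau(\vct y)$. Let $\Omega$ consist of the pairs $\rho=(\tau,b)$ in which $\tau$ has a nonnegative last entry, and take $\vct\theta_\rho=b\vct w_\tau/2^{5u}$ modulo one.
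\end{proof}

\subsection{From Counting to Attention}
\label{subsec:ov-to-att}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}(a)]
Let $D=\lfloor c\log n\rfloor$. For Boolean vectors $\vct x$ and $\vct y$, the indicator of $\vct x\cdot\vct y=0$ is the average of $\chi(b\,\vct x\cdot\vct y/(D+1))$ over $0\le b\le D$. Fix $b$ and put $\vct\theta(\vct y)=b\vct y/(D+1)$. It suffices to find $\sum_{\vct y}\chi(\vct x\cdot\vct\theta(\vct y))$ for every $\vct x$, to error $1/4$.

\emph{Packing.} Take $q$ from Lemma~\ref{lem:phase}(b), and let $\ell=\lfloor\eta\log n/\log q\rfloor$. After padding with zeros, index the coordinates by pairs $(j,t)$ with $j\in[k]$ and $0\le t<\ell$, where $k=\lceil D/\ell\rceil=O(c\eta^{-2}\log(c/\eta))$. Put $a_{jt}=\lfloor q\theta_{jt}\rfloor$, and define vectors $\vct X,\vct Y\in\Z^k$ with entries in $[0,n^\eta)$ by
$$X_j=\sum_tx_{jt}q^t,\qquad Y_j=\sum_ta_{jt}q^{\ell-1-t}.$$
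Both $\theta_{jt}$ and the fractional part of $q^tY_j/q^\ell$ lie in $[a_{jt}/q,(a_{jt}+1)/q)$. Consequently
$$\chi(\vct x\cdot\vct\theta)=\chi(\vct X\cdot\vct Y/q^\ell)\,\chi(\vct x\cdot\vct\epsilon),$$
where $\vct\epsilon$ depends only on $\vct y$ and $\|\vct\epsilon\|_\infty\le1/q$.

Expand the last factor by Lemma~\ref{lem:phase}(b), and round the real and imaginary parts of each $\delta_S(\vct y)$ to a dyadic grid of mesh at most $n^{-4}$. The error in each sum over $\vct y$ is $O(n^{-2})$. Enumerate the $O(n^\eta)$ sets $S$ and the $O(n^{2\eta})$ possible values $z$ of $\vct X\cdot\vct Y$, and apply bit splitting. Over all $b$, this leaves $O(n^{3\eta}\log^2n)$ tasks of the following form: for every $\vct X$, find the number $N_{\vct X}$ of marked vectors $\vct Y$ with $\vct X\cdot\vct Y=z$.

\emph{Counting ties.} Let $\beta=2\lceil\log n\rceil$. Use the queries $\beta(\vct X,1)^{\otimes2}$. Use the key $-(\vct Y,-z)^{\otimes2}$ for each marked vector, and the key $-(\vct0,1)^{\otimes2}$ for each unmarked one. Give all these keys the value zero. Add a zero key of value one, and one more query to equalize the sizes. The dimension is $(k+1)^2$, and all magnitudes are at most $n$.

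A marked key has score $-\beta(\vct X\cdot\vct Y-z)^2$, and an unmarked key has score $-\beta$. The output for $\vct X$ is therefore $1/(1+N_{\vct X}+\delta)$, where $0\le\delta\le n\e^{-\beta}\le1/n$. An approximation to error $n^{-4}$ determines its reciprocal to error $O(n^{-2})$, and hence determines $N_{\vct X}$.
\end{proof}

\begin{corollary}
\label{cor:barrier}
Suppose that, for every fixed $d$, attention with $C=4$ can be computed in time $O(n^{2-\sigma(d)})$, where $\sigma(d)\log d\to\infty$. Then $\COV_c$ can be solved in time $O(n^{2-\sigma'(c)})$, where $\sigma'(c)\log c\to\infty$.
\end{corollary}

\begin{proof}
We may assume $\sigma\le1$. Take $d=\lceil c^3\rceil$ and $\eta=\sigma(d)/10$. For large $c$ we have $\eta\ge1/\log c$, so the dimension in Theorem~\ref{thm:equiv}(a) is at most $d$. The reduction gives $\sigma'(c)=3\sigma(d)/5$.
\end{proof}

\subsection{From Attention to Counting}
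\label{subsec:att-to-ov}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}(b)]
Lemma~\ref{lem:windows} with $h=\lceil\eta\log n\rceil$ produces $n^\eta\polylog n$ halfspace instances with $\lambda\le C'\log n$, for a constant $C'$. Apply Lemma~\ref{lem:fourier} with $k=\lceil4C'/\eta\rceil$ and $\ell=\lfloor\eta\log n/k\rfloor$. Then $|\Omega|\le n^{9\eta}$ and $D=O(\log n)$. If every exponential is approximated to error $O(n^{-3})$, each count has error $O(n^{4\eta-2})$ and is recovered by rounding.

Fix $\rho$, take $q$ from Lemma~\ref{lem:phase}(b), and write $\vct\theta_\rho=\vct a/q+\vct\epsilon$ with $\vct a=\lfloor q\vct\theta_\rho\rfloor$. Expand $\chi(\vct\xi\cdot\vct\epsilon)$, round the coefficients, and split them into bits, as in the previous subsection. This leaves $O(n^\eta\log n)$ tasks. Each asks, for every $\vct\xi$, for the sum of $\chi(\vct\xi\cdot\vct a/q)$ over a marked set of vectors $\vct a$.

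Divide the $D$ coordinates into blocks of length at most $w$, where the constant $w$ is so large that $q^{\lceil D/w\rceil}=O(n^\eta)$. Enumerate a residue $t_B$ modulo $q$ for each block $B$. These residues determine $\chi(\vct\xi\cdot\vct a/q)$, so it suffices to count the marked $\vct a$ with $\vct\xi_B\cdot\vct a_B\equiv t_B$ for all $B$.

Introduce one Boolean coordinate for every block $B$ and every string $\vct s\in\{0,1\}^B$. The vector representing $\vct\xi$ has a one there if $\vct\xi_B=\vct s$. The vector representing $\vct a$ has a one there if $\vct a$ is unmarked or $\vct s\cdot\vct a_B\not\equiv t_B$. Two vectors are orthogonal exactly when the pair should be counted, and the dimension is $O(\log n)$. The total number of instances is $n^{12\eta}\polylog n$.
\end{proof}

\section{Products of Functions That Ignore Bits}
\label{sec:products}

\subsection{Controlled Exchanges}
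\label{subsec:exchanges}

Let $Y$ be a set of \emph{control} coordinates of a Boolean cube. Write a point as $(\gamma,\omega)$, where $\gamma\in\F_2^Y$. Fix disjoint pairs of the other coordinates, and give each pair a label $c\in\F_2^Y$. For $i\in\F_2^Y$, let $\pi_i$ exchange the two bits of every pair whose label satisfies $c\cdot i=1$. Define
$$\sigma_i(\gamma,\omega)=(\gamma+i,\pi_i\omega),\qquad\phi(\gamma,\omega)=(\gamma,\pi_\gamma\omega).$$
Since $\pi_i\pi_{i'}=\pi_{i+i'}$, the map $\phi$ is an involution and
\begin{equation}
\label{eq:frame}
\sigma_i(\phi(\gamma,\omega))=\phi(\gamma+i,\omega).
\end{equation}

\begin{lemma}
\label{lem:align}
Let $(s,s')$ be a pair with label $c$. Suppose that $f$ ignores $s$ and that $f'$ ignores $s'$. If $(c\cdot i,c\cdot i')=(0,1)$, then $f\circ\sigma_i$ and $f'\circ\sigma_{i'}$ both ignore $s$. If $(c\cdot i,c\cdot i')=(1,0)$, they both ignore $s'$.
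\end{lemma}

\begin{proof}
Exactly one of the two maps exchanges the pair, and it moves the ignored coordinate of its function to the other member of the pair.
\end{proof}

\subsection{The Induction on the Number of Factors}

\begin{proposition}
\label{prop:products}
Let $r$ be a power of two, let $m\ge1$ be an integer, and let $Z$ be a set with $|Z|\le2^m$. Let $X_0,X_1,\ldots,X_r$ be disjoint sets of coordinates of $\{0,1\}^\nu$, where $|X_0|\ge r^8m$ and each of $X_1,\ldots,X_r$ is numbered by $[L]$.

For every $z\in Z$, we are given a pattern $P_z\subseteq[L]$ with $|P_z|\ge r^8m$, and functions $f_{z,1},\ldots,f_{z,r}\colon\{0,1\}^\nu\to\Z$ that can be evaluated in time $T$. Suppose that $f_{z,j}$ ignores the coordinates of $X_j$ numbered by $P_z$. Then all $2^\nu$ values of
$$\sum_{z\in Z}\prod_{j=1}^rf_{z,j}$$
can be computed deterministically in time $2^\nu\poly(r,\nu,T)$.
\end{proposition}

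The pattern may depend on $z$, but it is the same for all $j$. This is what allows the induction to lose only a constant factor at each step.

\begin{proof}
For $r=1$, each $f_{z,1}$ depends on at most $\nu-m$ coordinates. Find its multilinear coefficients by the fast M\"obius transform, add the coefficients over all $z$, and evaluate the sum by the inverse transform. This uses at most $2^\nu$ evaluations and $O(\nu2^\nu)$ arithmetic operations. Now let $r\ge2$, and put $s=r^8m\ge256m$.

\emph{Labels.} Choose disjoint sets $Y_1,Y_2\subseteq X_0$ of size $10m$ as control coordinates. For $j\le r/2$ and $t\in[L]$, pair coordinate $t$ of $X_j$ with coordinate $t$ of $X_{j+r/2}$. Give this pair a label $c_t\in\F_2^{20m}$ that does not depend on $j$. We require that, for every $z$ and every $i\ne0$,
\begin{equation}
\label{eq:labels}
|\{t\in P_z:c_t=0\}|\ge s/12,\qquad|\{t\in P_z:c_t\cdot i=1\}|\ge s/12.
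\end{equation}
Choose the labels independently, each equal to zero with probability $1/2$ and uniform otherwise. Each of the at most $2^{21m}$ counts $N$ in~\eqref{eq:labels} is a sum of at least $s$ independent indicators of probability at least $1/4$. Hence $\mathbb E\,2^{-N}\le(7/8)^s\le2^{-s/6}$. The method of conditional expectations finds labels for which the sum of all the $2^{-N}$ is at most $2^{21m-s/6}$. It takes time $2^{41m}\poly(\nu)\le2^\nu\poly(\nu)$. Every count is then at least $s/6-21m\ge s/12$. Note that $s/12\ge(r/2)^8\cdot21m$.

\emph{The identity.} Let $H_1,H_2\subseteq\F_2^{20m}$ be the subspaces supported on $Y_1$ and $Y_2$. Put
$$F_z=\prod_{j\le r/2}f_{z,j},\quad F'_z=\prod_{j>r/2}f_{z,j},\quad
S_z=\sum_{i\in H_1}F_z\circ\sigma_i,\quad S'_z=\sum_{i'\in H_2}F'_z\circ\sigma_{i'}.$$
Expanding $S_zS'_z$ gives
\begin{equation}
\label{eq:aggregate}
\sum_zF_zF'_z=\sum_zS_zS'_z-\sum_z\ \sum_{\substack{(i,i')\in H_1\times H_2\\(i,i')\ne(0,0)}}\ \prod_{j\le r/2}(f_{z,j}\circ\sigma_i)(f_{z,j+r/2}\circ\sigma_{i'}).
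\end{equation}

\emph{The first sum.} By~\eqref{eq:frame},
$$(S_z\circ\phi)(\gamma_1,\gamma_2,\omega)=\sum_{\gamma\in\F_2^{Y_1}}\ \prod_{j\le r/2}(f_{z,j}\circ\phi)(\gamma,\gamma_2,\omega).$$
For fixed $z$, this is an instance of the proposition on $\nu-10m$ coordinates, with $r/2$ factors and with $10m$ in place of $m$. Its pattern is $\{t\in P_z:c_t=0\}$, because $\phi$ does not move these coordinates. Its spare set $X_0\setminus Y_1$ has at least $(r/2)^8\cdot10m$ elements. We solve this instance recursively, and likewise the one for $S'_z\circ\phi$, which ignores $Y_2$. For each $\omega$, the sum $\sum_z(S_z\circ\phi)(S'_z\circ\phi)$ is then the product of a $2^{10m}\times|Z|$ matrix and a $|Z|\times2^{10m}$ matrix. Theorem~\ref{thm:cop} applies, and composing with $\phi$ restores the original coordinates.

\emph{The second sum.} Here $i+i'\ne0$. By~\eqref{eq:labels}, at least $s/12$ positions $t\in P_z$ satisfy $c_t\cdot i\ne c_t\cdot i'$. For each of them, Lemma~\ref{lem:align} shows that $(f_{z,j}\circ\sigma_i)(f_{z,j+r/2}\circ\sigma_{i'})$ ignores coordinate $t$ of either $X_j$ or $X_{j+r/2}$. Which of the two it ignores does not depend on $j$. The second sum is therefore one instance with $r/2$ factors and at most $2^{21m}$ terms. Its blocks are $X_j\cup X_{j+r/2}$, numbered by $[2L]$, and its spare set is $X_0$.

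\emph{Cost.} A call on $\nu$ coordinates makes one call on $\nu$ coordinates and at most $2^{m+1}$ calls on $\nu-10m$ coordinates. The total size of the cubes thus at most doubles from one level to the next, and it is at most $2r2^\nu$ over the entire recursion. Any function in the recursion is a product of at most $r$ original functions at easily computed points. All integers have $\poly(r,\nu,T)$ bits. The work in each call is therefore its cube size times $\poly(r,\nu,T)$.
\end{proof}

\section{Low-Rank Matrices over Several Moduli}
\label{sec:moduli}

Let $N$ be a power of two. We view an $N\times N$ matrix as a function of $\log N$ row bits and $\log N$ column bits. A \emph{factorization of length $R$} is a pair of tables $\vct f,\vct g$ with values in $\Z^R$ and entries of magnitude at most $N^2$, where $\vct f$ depends only on the row and $\vct g$ only on the column. It represents the matrix $\vct f\cdot\vct g$.

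\subsection{Short Expansions by Rank Halving}

\begin{lemma}
\label{lem:short}
Let $w\ge2$ and $s$ be positive integers such that $w$ divides $s$ and $\log N\ge100w^2s$. Let $\mathcal T$ consist of $7w^2s$ row bits and $7w^2s$ column bits. There are $J\le(6w)^{2s/w}$ triples $(\psi_\tau,U_\tau,V_\tau)$, where $\psi_\tau$ is a permutation of $\{0,1\}^{\mathcal T}$ and $U_\tau,V_\tau$ are disjoint $s$-element subsets of $\mathcal T$, with the following property. Every factorization of length at most $2^s$ has an expansion
$$\vct f\cdot\vct g=\sum_{\tau=1}^JF_\tau G_\tau$$
in which $F_\tau\circ\psi_\tau$ ignores $U_\tau$ and $G_\tau\circ\psi_\tau$ ignores $V_\tau$. The values of $F_\tau$ and $G_\tau$ are integers of $O(\log N)$ bits. After preprocessing in time $JN^22^{-s}\polylog N$, each of $F_\tau$, $G_\tau$, and $\psi_\tau$ can be evaluated in time $\polylog N$.
\end{lemma}

\begin{proof}
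Inside $\mathcal T$, reserve $s$ row bits and $s$ column bits, and form $4s$ disjoint \emph{levels} from the rest. A level has $w$ control bits, taken from the row, together with $w$ row words and $w$ column words of $w$ bits each. Pair the bits of the $t$-th row word with those of the $t$-th column word, and label these pairs by the $t$-th unit vector of $\F_2^w$. This defines maps $\sigma_i$ and $\phi$ for each level, as in Section~\ref{subsec:exchanges}.

We build a tree that processes one new level at each depth. A node represents a function $(\vct f\cdot\vct g)\circ\psi$, where $\psi$ is a product of the involutions $\phi$ of some processed levels. We maintain that, outside the processed levels, $\vct f$ ignores all column bits and $\vct g$ ignores all row bits. The root holds the given factorization, padded to length $2^s$, and the identity map.

\emph{One step.} Split $\vct f=(\vct f_1,\vct f_2)$ and $\vct g=(\vct g_1,\vct g_2)$ into halves. Using the maps of the next level, put $\vct A_0=\vct f_2$ and $\vct B_0=\vct g_2$, and for $i\ne0$ put $\vct A_i=-\vct f_1\circ\sigma_i$ and $\vct B_i=\vct g_1\circ\sigma_i$. Then
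\begin{equation}
\label{eq:halve}
\vct f\cdot\vct g=\Bigl(\sum_i\vct A_i\Bigr)\cdot\Bigl(\sum_i\vct B_i\Bigr)+\sum_i(\vct f_1\cdot\vct g_1)\circ\sigma_i-\sum_{i\ne i'}\vct A_i\cdot\vct B_{i'}.
\end{equation}
Indeed, the first and third terms together equal $\vct f_2\cdot\vct g_2-\sum_{i\ne0}(\vct f_1\cdot\vct g_1)\circ\sigma_i$. We form children from the three terms as follows.
\begin{itemize}
\item The first term is the \emph{private} child. Its vectors have half the length.
\item By~\eqref{eq:frame}, the second term composed with $\phi$ is the inner product of the concatenations $(\vct f_1(\phi(\gamma,\omega)))_\gamma$ and $(\vct g_1(\phi(\gamma,\omega)))_\gamma$. These form one child, whose permutation is $\phi\circ\psi$. Both vectors ignore the $w$ control bits.
\item Group the pairs in the third term by the first position $t$ with $i_t\ne i'_t$ and by the value of $i_t$. Concatenation turns each of the $2w$ groups into one child. By Lemma~\ref{lem:align}, its two vectors ignore a common word.
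\end{itemize}
Call the last $2w+1$ children \emph{shared}, and pad their vectors to exactly $4^w$ times the parent's length. A step acts only on its own level. It therefore preserves the maintained condition, and any earlier bits that both vectors ignore remain ignored.

\emph{Leaves.} Stop when a path has taken $s/w$ shared steps or the length has dropped to one. In the first case, both vectors ignore a common set $U_\tau$ of $s$ bits. Take $F_\tau=(\vct f\cdot\vct g)\circ\psi$ and $G_\tau=1$, and let $V_\tau$ be the reserved row bits. In the second case, take $F_\tau=\vct f\circ\psi$ and $G_\tau=\vct g\circ\psi$, and let $U_\tau$ and $V_\tau$ be the reserved column and row bits. In both cases $\psi_\tau=\psi$, which is an involution. None of the triples depends on the factorization.

The shared steps multiply the length by at most $4^s$ in total. A path therefore has at most $3s$ private steps, and $4s$ levels suffice. A leaf is determined by its shared steps, so
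$$J\le\sum_{j\le s/w}\binom{4s}{j}(2w+1)^j\le\bigl(4\e w(2w+1)\bigr)^{s/w}\le(6w)^{2s/w}.$$

\emph{Cost.} Vectors have length at most $2^{3s}$, and their entries have magnitude at most $N^22^{3sw}\le N^3$. Each vector depends on at most $\log N+7w^2s$ bits, so the tables at one node can be built in time $N^{1.1}\polylog N$. At a leaf of the first kind we also tabulate $\vct f\cdot\vct g$, which has $N^22^{-s}$ entries after removing $U_\tau$. For each assignment to $\mathcal T\setminus U_\tau$, this is a matrix product with outer dimension at least $N^{0.9}$ and inner dimension at most $2^{3s}\le N^{0.01}$. Theorem~\ref{thm:cop} gives the stated time.
\end{proof}

\subsection{Removing the Moduli One at a Time}

\begin{theorem}[Several moduli]
\label{thm:moduli}
Let $r\ge4$ be a power of two, let $m\ge(2r)^4$ be an integer, and let $\log N\ge(2r)^{36}m$. Let $|Z|\le2^m$, and let $Q_1,\ldots,Q_{r-1}$ be integers in $(2^m,N]$. For each $z\in Z$, let $B_{z,0}$ be an $N\times N$ integer matrix, and let $B_{z,1},\ldots,B_{z,r-1}$ be $N\times N$ matrices with entries in $\{0,1\}$.

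Suppose that we are given factorizations of length at most $2^{(2r)^8m}$ that represent $B_{z,0}$ exactly, and $B_{z,i}$ modulo $Q_i$ for $i\ge1$. Then the sum of entrywise products
$$\sum_{z\in Z}\ \prod_{i=0}^{r-1}B_{z,i}$$
can be computed exactly and deterministically in time $N^22^{m/r}(\log N)^{O(r)}$.
\end{theorem}

\begin{proof}
\emph{Expansion.} Put $w=(2r)^{12}$, and let $s$ be the least multiple of $w$ with $s\ge(2r)^8m$. Then $s\le2(2r)^8m$ and $\log N\ge100w^2s$. Since $7rw^2s+s\le\log N$, we can choose disjoint sets $\mathcal T_0,\ldots,\mathcal T_{r-1}$ as in Lemma~\ref{lem:short}, and a set $X_0$ of $s$ further bits. As $\log(6w)\le(2r)^2$, the number of terms in that lemma satisfies
$$\log J\le\frac{4(2r)^8m\,(2r)^2}{(2r)^{12}}=\frac m{r^2}.$$
Apply the lemma to the factorization of each $B_{z,i}$, using the set $\mathcal T_i$. Because $|Z|J\le2^s$, the total preprocessing time is $rN^2\polylog N$. Then apply bit splitting to all $F_\tau$ and $G_\tau$. We obtain
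\begin{equation}
\label{eq:expansion}
B_{z,i}\equiv\sum_{\kappa\in\mathcal K}c_\kappa F_{z,i,\kappa}G_{z,i,\kappa}\pmod{Q_i},
\end{equation}
with equality over $\Z$ when $i=0$. Here $|\mathcal K|=O(J\log^2N)$, and all the functions take values in $\{0,1\}$. The coefficients $c_\kappa$, the permutations, and the ignored sets do not depend on $z$.

For $0\le t\le r$, define the matrices
$$O_{\kappa_0,\ldots,\kappa_{t-1}}=\sum_{z\in Z}\ \prod_{i<t}F_{z,i,\kappa_i}G_{z,i,\kappa_i}\ \prod_{i\ge t}B_{z,i}.$$
The desired matrix is the one with $t=0$.

\emph{The case $t=r$.} Fix $\kappa_0,\ldots,\kappa_{r-1}$. The associated permutations act on disjoint sets of bits. After composing with all of them, the $2r$ factors ignore disjoint sets of $s$ bits each, none of which meets $X_0$. Proposition~\ref{prop:products}, with $2r$ factors and the patterns $P_z=[s]$, computes $O_{\kappa_0,\ldots,\kappa_{r-1}}$ in time $N^2\polylog N$.

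\emph{Descent.} For $t=r-1,\ldots,1$, equation~\eqref{eq:expansion} gives
$$O_{\kappa_0,\ldots,\kappa_{t-1}}\equiv\sum_{\kappa_t\in\mathcal K}c_{\kappa_t}O_{\kappa_0,\ldots,\kappa_t}\pmod{Q_t}.$$
Each entry on the left is a sum of at most $2^m$ numbers from $\{0,1\}$. Since $Q_t>2^m$, the congruence determines it as an integer. For $t=0$ the same relation holds over $\Z$. The total time is $|\mathcal K|^rN^2\polylog N$, which is within the claimed bound.
\end{proof}

\section{Halfspace Counting and the Main Theorem}

\subsection{Parameters}
\label{subsec:params}

Consider a halfspace instance with $\lambda\le C\log n$. Let $r$ be the least power of two with $r\ge A\log(4Cd)$, where $A\ge44$ is an absolute constant chosen below. Set
$$\Lambda=33(2r)^{36},\qquad k=4C\Lambda,\qquad\ell=\Bigl\lfloor\frac{\log n}{k\Lambda}\Bigr\rfloor,\qquad u=k\ell,\qquad m=11u.$$
Since $r=O((\log n)^{0.01})$, we have $\ell=\Omega((\log n)^{0.28})$. For large $n$ it follows that $2^\ell\ge8dk^2$, that $m\ge(2r)^4$, and that
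\begin{equation}
\label{eq:u}
\frac{\log n}{2\Lambda}\le u\le\frac{\log n}{\Lambda}.
\end{equation}
Hence $k^2\ell=ku\ge2\lambda$, and Lemma~\ref{lem:fourier} applies. Let $N$ be the largest power of two with $N\le\sqrt n$. Then $\log N\ge\frac13\log n\ge(2r)^{36}m$.

Multiply the primes in increasing order until their product $q$ is at least $96d^2k^3$. Each prime is at most one more than the product of the earlier ones, so $q\le(96d^2k^3)^2$. Thus $\log q=O(\log(4Cd)+\log r)$ with an absolute constant, and we choose $A$ so large that $q\le2^{r-1}$. Then $q$ has fewer than $r$ prime factors, each at most $r^2$. Moreover $6D/u\le q\le2^u$.

\subsection{Proof of Theorem~\ref{thm:hc}}
\label{subsec:hcproof}

\begin{proof}
Divide the vectors $\vct y$ into groups of size $2^u$. A \emph{tile} consists of $N$ vectors $\vct x$, which index its rows, and $N$ groups, which index its columns. Incomplete tiles are padded with unmarked zero vectors. For every tile we compute the matrix whose entry at $\vct x$ and a group is the sum of $\mu_{\vct y}\ind{\vct x\cdot\vct y\ge0}$ over that group.

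\emph{The matrices.} Write $\vct\theta_\rho(\vct y)=\vct a/q+\vct\epsilon$ with $\vct a=\lfloor q\vct\theta_\rho(\vct y)\rfloor$, and let $\delta_S$ be as in Lemma~\ref{lem:phase}. Let $Z=[2^u]\times\Omega\times\{0,\ldots,q-1\}$, so that $|Z|\le2^m$. For $z=(j,\rho,t)$ we define matrices as follows, where $\vct\xi=\vct\xi(\vct x)$ belongs to the row and $\vct y$ is the $j$-th member of the column's group. If $p_i$ is the $i$-th prime factor of $q$, put
$$B_{z,i}=\ind{\vct\xi\cdot\vct a\equiv t\bmod p_i},\qquad Q_i=p_i^{m+1}.$$
For the remaining indices $1\le i<r$, use the all-ones matrix and $Q_i=2^{m+1}$. All moduli lie in $(2^m,N]$. Finally, put
$$B_{z,0}=\sum_{|S|<6u}\xi_Sb_S,$$
where $b_S$ is an integer within one of $N\mu_{\vct y}\operatorname{Re}(\chi(t/q)\delta_S)$.

\emph{Their ranks.} By definition, $B_{z,0}$ is a polynomial in $\vct\xi$ whose coefficients depend only on $z$ and the column. By Lemma~\ref{lem:residue}, the same holds for $B_{z,i}$ modulo $Q_i$, and we reduce its coefficients modulo $Q_i$. All degrees are at most $g=2r^2m$. Since $3+3D/g\le q$, the bound~\eqref{eq:monomials} gives factorizations of length at most
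$$R=q^g\le2^{2r^3m}\le2^{(2r)^8m}.$$
All of them can be written down in time $|Z|RN\poly(d,\log n)\le N^2$. Theorem~\ref{thm:moduli} therefore computes $\Sigma=\sum_z\prod_iB_{z,i}$.

\emph{Correctness.} Fix $j$ and $\rho$. By the Chinese remainder theorem, $\prod_{i\ge1}B_{z,i}$ equals one for $t=\vct\xi\cdot\vct a\bmod q$, and zero for all other $t$. For this $t$ we have $\chi(t/q)\chi(\vct\xi\cdot\vct\epsilon)=\chi(\vct\xi\cdot\vct\theta_\rho)$. Lemma~\ref{lem:phase}(a), with degree bound $6u$, gives
$$\bigl|B_{z,0}/N-\mu_{\vct y}\operatorname{Re}\chi(\vct\xi\cdot\vct\theta_\rho)\bigr|\le2\cdot2^{-6u}+R/N\le3\cdot2^{-6u}.$$
There are at most $2^{10u}$ pairs $(j,\rho)$. By Lemma~\ref{lem:fourier}, each entry of $2^{-5u}\Sigma/N$ is within $3\cdot2^{-u}<1/2$ of the required count. Rounding recovers the counts exactly, and adding them over the groups gives the output.

\emph{Cost.} There are $O(n^2/(N^22^u))$ tiles, and each takes time $N^22^{m/r}(\log N)^{O(r)}$. We have $m/r\le u/4$ because $r\ge44$. By~\eqref{eq:u}, $u=\Omega((\log n)^{0.64})$, so $(\log N)^{O(r)}\le2^{u/4}$ for large $n$. The total time is
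$$O(n^22^{-u/2})=O\bigl(n^{2-1/(4\Lambda)}\bigr),$$
and $\Lambda=O(\log^{36}(4Cd))$ with an absolute constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{subsec:mainproof}

\begin{proof}
The instances produced by Lemma~\ref{lem:windows} have dimension $d+1$ and $O(C\log n)$ bits. Theorem~\ref{thm:hc} solves each of them in time $O(n^{2-\sigma})$, where $\sigma=\Theta(1/\log^{36}(4Cd))$. Apply the lemma with $h=\lceil\sigma\log n/4\rceil$. The number of instances is
$$n^{\sigma/4}(d+1)^{O(C/\sigma)}\polylog n=n^{\sigma/4}\,2^{O((\log n)^{0.37})}.$$
This is $O(n^{\sigma/2})$, because $\sigma\log n=\Omega((\log n)^{0.64})$. The total time, including that of the reduction, is $O(n^{2-\sigma/2})$.
\end{proof}

\section{Conclusion and Further Directions}

On polynomially bounded inputs, the exponent $2-\Theta(1/d)$ is not the true complexity of attention, halfspace counting, or maximum inner product. All three admit the saving $1/\polylog d$. For attention, this is within a polynomial of the largest saving possible without a better algorithm for Orthogonal Vectors.

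\paragraph{Optimal exponents.}
It remains to close the gap between $\log^{36}d$ and $\log d$. Our method spends a separate part of the index bits on every prime, so reaching $O(\log d)$ appears to need a further idea. Equation~\eqref{eq:limit} also shows that a proof of the conjecture of Huang and Chen must relate exact counting to optimization.

\paragraph{Precision dependence.}
Can the exponent be made independent of $C$? This would give $\alpha_{\ATT}(d)\le2-1/\polylog d$. The dependence enters through Lemma~\ref{lem:fourier}, where the length of the Boolean string grows with the precision.

\paragraph{Small dimensions.}
Our algorithm does not improve the geometric bounds when $d$ is small. It would be interesting to find the least dimension in which algebraic methods beat them.

\end{document}
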